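# Close Expected C\*-Subalgebras and Completely Positive Almost Isometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that two sufficiently close separable C\*-subalgebras of a C\*-algebra are isomorphic as soon as one of them is the range of a conditional expectation. The constant is universal, and there is no hypothesis of nuclearity, exactness or finite index. On a separable Hilbert space the two algebras are unitarily conjugate if they are completely close, and the recent solution of the similarity problem removes this proviso. We also show that a completely positive, almost isometric bijection between separable C\*-algebras exists only if the algebras are isomorphic. The proofs combine a fixed point theorem for projections in von Neumann algebras with a theorem that produces isomorphisms of C\*-algebras from conjugacies of their biduals. The latter also gives a short proof of the perturbation theorem of Christensen, Sinclair, Smith, White and Winter for nuclear C\*-algebras.

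## §1. Introduction

For C\*-subalgebras $A,B$ of a C\*-algebra $C$, let $d(A,B)$ be the Hausdorff distance between their unit balls. Kadison and Kastler [12] asked whether close operator algebras are unitarily conjugate. Answering a question of Takesaki, Brown [1] proved that $\sigma$-unital hereditary subalgebras are isomorphic when their open projections are at distance less than $1$. He also proved that completely order isomorphic $\sigma$-unital algebras are isomorphic. In [1, 7.1] he related these theorems to two perturbation problems, whose isomorphism versions are as follows.

(Q1) If there is an almost isometric linear bijection from $A$ to $B$, which may be assumed completely positive, is $A$ isomorphic to $B$?

(Q2) If $d(A,B)$ is small, is $A$ isomorphic to $B$?

Without separability both answers are negative ([3], [1, 6.2]). For separable nuclear algebras, (Q2) and its spatial form were settled in [8]. Ricard and Roydor [17] settled the completely bounded form of (Q1) for the same class and for von Neumann algebras. Conditional expectations have been used in (Q2) together with a finite index hypothesis [10] or an amenable crossed product structure [9]. Recently the Kadison–Kastler conjecture was proved for von Neumann algebras [14], while its spatial form was disproved for separable C\*-algebras [15]. Thus the separable conjecture needs an additional hypothesis.

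We prove that a conditional expectation is enough, and we settle the completely positive form of (Q1). Let $A$ be an arbitrary separable C\*-algebra.

* *If $\varphi\colon A\to B$ is a completely positive bijection with $\|\varphi\|\,\|\varphi^{-1}\|\le 1+10^{-12}$, then $A\cong B$* (5.2).
* *If $d(A,B)<10^{-13}$ and there is a conditional expectation of $C^*(A,B)$ onto $B$, then $A\cong B$* (5.3, which also contains the spatial statements).

Nothing is assumed about the positivity or complete boundedness of $\varphi^{-1}$, and the expectation need not be faithful.

The paper is arranged as follows. §2 collects preliminaries. §3 passes from the biduals to the algebras themselves. Its main theorem applies equally to hereditary, nuclear and expected subalgebras, and convexity takes over the role that amenability plays in [8]. §4 contains the fixed point theorem, which supplies the hypothesis of §3. The main results are in §5, and §6 discusses their limits.

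## §2. Preliminaries

For $A\subset C$ we identify $A^{**}$ with the $\sigma$-weak closure of $A$ in $C^{**}$. States and representations of $C$ are extended normally to $C^{**}$. We write $\tilde A$ for $A$ with a new unit adjoined, even when $A$ is unital, so that $\tilde A^{**}=A^{**}\oplus\mathbb C$. Homomorphisms preserve adjoints. We put $d_{cb}(A,B)=\sup_n d(M_n(A),M_n(B))$.

A subalgebra $B\subset C$ is *relatively weakly injective*, in Kirchberg's terminology, if there is a completely positive contraction $E\colon C\to B^{**}$ which is the identity on $B$. The normal extension of $E$ is then a conditional expectation of $C^{**}$ onto $B^{**}$, and in particular a bimodule map. Ranges of conditional expectations are relatively weakly injective. So are hereditary subalgebras (compress by the open projection) and nuclear subalgebras (for which $B^{**}$ is injective).

The first lemma is the convexity argument familiar from the construction of quasi-central approximate identities.

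**2.1. Lemma.** *Let $S$ be a convex subset of a Banach space $Y$, and let $y\in Y^{**}$ lie in the weak\* closure of $S$. Let $T_1,\dots,T_m$ be continuous affine maps from $Y$ to Banach spaces, with $\|T_i^{**}y\|<c_i$. Then $y$ lies in the weak\* closure of*
$$S_0=\{s\in S:\|T_is\|<c_i\text{ for all }i\}.$$
*If $Y$ is a C\*-algebra, $y$ lies in the strong\* closure of $S_0$.*

*Proof.* The conditions defining a weak\* neighborhood of $y$ can be included among the $T_i$. So it suffices to show that $S_0\neq\emptyset$. If $S_0$ is empty, the Hahn–Banach theorem gives functionals $f_i$, not all zero, with
$$\operatorname{Re}\sum f_i(T_is)\ge\sum c_i\|f_i\|\qquad(s\in S).$$
This inequality passes to $y$, contradicting the hypothesis. For the last sentence, a convex set has the same $\sigma$-weak and $\sigma$-strong\* closures. ∎

If $x$ is an element or a column with $x^*x$ invertible, put $\operatorname{pol}x=x(x^*x)^{-1/2}$. On $\{x:\|x-1\|\le 1/4\}$ this map takes unitary values and is strong\* continuous.

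**2.2. Lemma.**

(i) *If $\|x-1\|\le1/4$ and $v=\operatorname{pol}x$, then $\|v-1\|\le2\|x-1\|$, and $\|vav^*-b\|\le7\|xa-bx\|$ for all self-adjoint $a,b$.*

(ii) *Let $e$ be a projection and $k$ a self-adjoint element with $\|k-e\|\le1/8$. Let $p$ be the spectral projection of $k$ for $(1/2,\infty)$. Then $\|p-e\|\le2\|k-e\|$, and $\|[p,x]\|\le4\|[k,x]\|$ for all $x$.*

(iii) *If $e,q$ are projections with $\|q-e\|\le1/4$, there is a unitary $u\in C^*(1,e,q)$ with $uqu^*=e$ and $\|u-1\|\le2\|q-e\|$.*

*Proof.* (i) The first estimate follows from $\|v-x\|=\|1-|x|\|\le\|x-1\|$. Let $r=\|xa-bx\|$ and $h=(x^*x)^{-1/2}$. Then $\|[x^*x,a]\|\le\frac52r$. Since $\|1-x^*x\|\le\frac9{16}$, the binomial series gives
$$\|[h,a]\|\le\tfrac12\left(\tfrac{7}{16}\right)^{-3/2}\cdot\tfrac52r\le4.4\,r.$$
Now use $va-bv=x[h,a]+(xa-bx)h$.

(ii) The spectrum of $k$ lies within $\|k-e\|$ of $\{0,1\}$, which gives the first estimate. For the second, integrate the resolvent over the circle of radius $1/2$ about $1$.

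(iii) Apply (i) to $x=eq+(1-e)(1-q)=1+(2e-1)(q-e)$, which satisfies $xq=ex$. ∎

**2.3. Results quoted from the literature.** Statement (a) is used only in 3.4. Statements (b) and (c) are used only for the spatial assertions in 5.3.

(a) ([6, Theorem 6.5 and Corollary 4.2(c)], as restated in [8, §2].) If $d(A,B)<1/101$ and $A$ is nuclear, then $B$ is nuclear. If $M,N$ are injective von Neumann algebras with a common unit and $d(M,N)<t<1/8$, then $uMu^*=N$ for a unitary $u\in(M\cup N)''$ with $\|u-1\|\le12t$.

(b) (The distance formula; see [2].) For a unital C\*-algebra $A\subset B(H)$ and $T\in B(H)$,
$$\operatorname{dist}(T,A')=\tfrac12\|\operatorname{ad}T|_A\|_{cb}.$$

(c) (The solution of the similarity problem in the preprint [13]; see [2] for this formulation.) There is a universal constant $K$ such that, in the situation of (b), $\operatorname{dist}(T,A')\le K\|\operatorname{ad}T|_A\|$.

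## §3. Conjugate biduals

In 3.1 and 3.2, $C$ is unital and $B$ is a relatively weakly injective subalgebra containing the unit. We write $E\colon C^{**}\to B^{**}$ for the normal expectation. We are given a C\*-subalgebra $A\subset C$ and a unitary $u\in C^{**}$ such that
$$uAu^*\subset B^{**},\qquad\|u-1\|<\gamma\le1/50 .$$

The set of unitaries $v$ for which $vav^*$ is near $B$ is not convex, so 2.1 cannot be applied to it. We apply convexity instead to the range projection of a column of approximants to $u$.

**3.1. Proposition.** *There is a net of unitaries $v\in C$ with $\|v-1\|\le3\gamma$ such that $v\to u$ strong\* and $\operatorname{dist}(vav^*,B)\to0$ for every $a\in A$.*

*Proof.* Fix a finite set $F$ of self-adjoint contractions in $A$, a state $\omega$ of $C$, and $0<\epsilon<1/3$. Write $\|x\|_\omega=\omega(x^*x)^{1/2}$, for columns as well as elements. We find a unitary $v\in C$ with
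$$\|v-1\|\le3\gamma,\qquad\operatorname{dist}(vav^*,B)\le35\epsilon\quad(a\in F),\qquad\|v-u\|_\omega\le3\epsilon+\sqrt{6\epsilon}.$$
This suffices, because finitely many states can be averaged, and the strong and strong\* topologies agree on the unitary group. Put $\omega'=\omega(u^*\,\cdot\,u)$.

By Kaplansky's density theorem there are nets of unitaries $u_i\in C$, with $\|u_i-1\|\le\|u-1\|$, and of self-adjoint contractions $b_i(a)\in B$, such that $u_i\to u$ and $b_i(a)\to uau^*$ strong\*. Put $r_i(a)=b_i(a)u_i-u_ia$. Then $r_i(a)^*r_i(a)\to0$ weakly in $C$.

Apply Mazur's theorem to a sufficiently late tail of the net. We obtain indices, relabeled $1,\dots,n$, and convex coefficients $\lambda_j$ such that, with $\bar u=\sum\lambda_ju_j$,
$$\Big\|\sum_j\lambda_jr_j(a)^*r_j(a)\Big\|<\epsilon^2\quad(a\in F),\qquad\|u_j-u\|_\omega<\epsilon,\qquad\omega'(E(1-\bar u\bar u^*))<\epsilon^2 .$$
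The last condition holds for every convex combination from a late tail, since $\omega'\circ E$ is a normal state and $u_i^*\to u^*$ strongly.

Form the isometric columns $V=(\lambda_j^{1/2}u_j)_j$ and $\xi=(\lambda_j^{1/2}1)_j$, and put $D(a)=\operatorname{diag}(b_j(a))\in M_n(B)$. Then $\|V-\xi\|<\gamma$ and $\|D(a)V-Va\|<\epsilon$. Consequently
$$\|VV^*-\xi\xi^*\|<\gamma,\qquad\|[D(a),VV^*]\|=\|(1-VV^*)D(a)V\|<\epsilon .$$
Apply $E$ to the entries of $VV^*$, and note that $\xi^*VV^*\xi=\bar u\bar u^*$. Lemma 2.1 then gives a positive contraction $k\in M_n(B)$ with
$$\|k-\xi\xi^*\|<\gamma,\qquad\|[D(a),k]\|<\epsilon\quad(a\in F),\qquad\omega'(1-\xi^*k\xi)<\epsilon^2 .$$
Let $p\in M_n(B)$ be the spectral projection of $k$ for $(1/2,1]$. By 2.2(ii) and the inequality $1-p\le2(1-k)$,
$$\|p-\xi\xi^*\|<2\gamma,\qquad\|[D(a),p]\|<4\epsilon,\qquad\omega'(1-\xi^*p\xi)<2\epsilon^2 .$$

The column $W=\operatorname{pol}(p\xi)$ has entries in $B$, and $W^*W=1$, $WW^*=p$. Since $W^*\xi=(\xi^*p\xi)^{1/2}$,
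$$0\le1-W^*\xi\le1-\xi^*p\xi\le4\gamma^2 .$$
Let $t=W^*V\in C$. This is a contraction with $\|t-1\|\le\gamma+4\gamma^2\le3\gamma/2$. Hence $v=\operatorname{pol}t$ satisfies $\|v-1\|\le3\gamma$.

For $a\in F$ put $b=W^*D(a)W\in B$. Then
$$ta-bt=W^*(Va-D(a)V)+W^*D(a)(1-p)V$$
has norm at most $5\epsilon$. By 2.2(i), $\|vav^*-b\|\le35\epsilon$.

Finally, $\|W-\xi\|_{\omega'}^2=2\omega'(1-W^*\xi)<4\epsilon^2$, so
$$\|t-u\|_\omega\le\|V-Wu\|_\omega\le\|V-\xi u\|_\omega+\|\xi-W\|_{\omega'}<3\epsilon .$$
It follows that $\|v-t\|_\omega^2=\omega((1-|t|)^2)\le1-\|t\|_\omega^2\le6\epsilon$. ∎

Next we correct these unitaries by unitaries of $B$ so that they converge. The intertwining scheme and the device used for surjectivity come from [6, Theorem 6.1] and [8, §4]. The correcting unitaries are supplied by $E$ and 2.1.

**3.2. Theorem.** *Assume also that $A$ is separable. Let $F\subset A$ be finite, and let $\pi$ be a unital representation of $C$ on a separable Hilbert space. There are unitaries $w_n\in B$ and $v_n\in C$, with $\|v_n-1\|\le3\gamma$, such that the products $x_n=w_nv_n$ have the following properties.*

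(i) *For every $a\in A$ the norm limit $\theta(a)=\lim x_nax_n^*$ exists and lies in $B$. Moreover $\|\theta(a)-a\|\le7\gamma\|a\|$ for $a\in F$.*

(ii) *$\pi(x_n)\to z\pi(u)$ strong\*, for some unitary $z\in\pi(B)''$.*

*Suppose in addition that $e$ is a central projection of $B$, that $eB$ is separable, and that each contraction in $eB$ is within $1/4$ of $eae$ for some contraction $a\in A$. Then we can also arrange that*

(iii) *$e\theta(A)=eB$.*

*Proof.* If no $e$ is given, take $e=0$. Put $\epsilon_n=2^{-n}\gamma/32$. Let $(c_n)$ be a dense sequence of self-adjoint contractions in $A$. Let $(b_n)$ be a sequence of self-adjoint contractions in $eB$, each of whose tails is dense among all such contractions. Let $\Delta$ be a complete metric for the strong\* topology on the unitary group of the representation space of $\pi$.

We choose recursively $w_n$, $v_n$, and increasing finite sets $F_n\ni c_n$ of self-adjoint contractions in $A$. Put
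$$z_n=w_n\operatorname{pol}E(v_nu^*).$$
This is a unitary of $B^{**}$, since $\|E(v_nu^*)-1\|\le4\gamma$. We require that

1. $\operatorname{dist}(v_nav_n^*,B)<\epsilon_n$ for $a\in F_n$;
2. $\|x_{n+1}ax_{n+1}^*-x_nax_n^*\|\le16\epsilon_n$ for $a\in F_n$;
3. $\Delta(\pi(z_{n+1}),\pi(z_n))<2^{-n}$ and $\Delta(\pi(x_{n+1}),\pi(z_nu))<2^{-n}$;
4. $\|ex_{n+1}a_nx_{n+1}^*e-b_n\|\le\frac14+30\gamma$ for some $a_n\in F_{n+1}$.

Let $F_1$ consist of $c_1$ and the real and imaginary parts of $a/\|a\|$ for $0\ne a\in F$. Take $w_1=1$, and take $v_1$ from 3.1.

Suppose stage $n$ is complete. Choose a self-adjoint contraction $a_n\in A$ with $\|ea_ne-w_n^*b_nw_n\|\le1/4$, and put $F_{n+1}=F_n\cup\{a_n,c_{n+1}\}$. Let $v$ belong to the net of 3.1, late enough that $\operatorname{dist}(vav^*,B)<\epsilon_{n+1}$ on $F_{n+1}$.

For $a\in F_n$ choose self-adjoint $b(a),b'(a)\in B$ at distance less than $\epsilon_n$ from $v_nav_n^*$ and $vav^*$, respectively. The unitary $s=v_nv^*$ satisfies
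$$\|s-1\|\le6\gamma,\qquad\|sb'(a)-b(a)s\|<2\epsilon_n\quad(a\in F_n).$$
The same inequalities hold for $E(s)$. By 2.1 they hold for elements $y\in B$ arbitrarily strong\* close to $E(s)$.

For such a $y$ put $w=\operatorname{pol}y$. By 2.2(i), $\|w-1\|\le12\gamma$ and $\|wb'(a)w^*-b(a)\|\le14\epsilon_n$. Thus the choice $w_{n+1}=w_nw$, $v_{n+1}=v$ satisfies (1) and (2). It also satisfies (4), because $\|x_{n+1}-w_n\|\le15\gamma$ and $w_n$ commutes with $e$.

We can let $(v,y)$ run through a net with $v\to u$ and $y\to E(v_nu^*)$ strong\*. Along this net
$$w_nw\to z_n,\qquad w_nwv\to z_nu,\qquad w_nw\operatorname{pol}E(vu^*)\to z_n .$$
A sufficiently late pair therefore satisfies (3), and the recursion is complete.

Conditions (1) and (2) give (i); for the estimate on $F$, note that $2\sum16\epsilon_n=\gamma$. By (3), $\pi(z_n)$ converges to a unitary $z\in\pi(B)''$, and (ii) follows. By (2) and (4), every self-adjoint contraction of $eB$ has distance at most $\frac14+30\gamma<1$ from the self-adjoint part of the C\*-algebra $e\theta(A)$. Riesz's lemma gives (iii). ∎

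**3.3. Theorem.** *Let $A,B$ be C\*-subalgebras of a C\*-algebra $C$, with $A$ separable and $B$ relatively weakly injective. Let $u\in C^{**}$ be a unitary with $\|u-1\|<1/50$.*

*If $uAu^*\subset B^{**}$, there is an embedding $\theta\colon A\to B$ which is a point-norm limit of conjugations by unitaries of $\tilde C$. If $uA^{**}u^*=B^{**}$, then $\theta$ can be chosen to be an isomorphism onto $B$. In either case, given a representation $\pi$ of $C$ on a separable Hilbert space, we can arrange that $\pi(\theta(a))=U\pi(a)U^*$ for a unitary $U\in\pi(C)''$.*

*Proof.* Replace $u$ by $u\oplus1\in\tilde C^{**}$, extend $E$ and $\pi$ unitally, and apply 3.2 to $\tilde A,\tilde B\subset\tilde C$. Since $C$ is an ideal, $\theta(A)\subset\tilde B\cap C=B$. Take $U=z\pi(u)$.

Suppose $uA^{**}u^*=B^{**}$. A contraction $b\in\tilde B$ is at distance less than $1/25$ from $u^*bu\in\tilde A^{**}$. By 2.1 it is at distance less than $1/25$ from a contraction in $\tilde A$. In particular $\tilde B$ is separable, since otherwise its unit ball would contain an uncountable $\frac12$-separated set. So 3.2(iii) applies with $e=1$. Then $\theta(\tilde A)=\tilde B$, and hence $\theta(A)=B$. ∎

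**3.4. Corollary** (Christensen, Sinclair, Smith, White and Winter [8]). *Let $A,B\subset B(H)$, with $A$ separable and nuclear and $d(A,B)<1/2400$. Then $A\cong B$. If $H$ is separable, then $UAU^*=B$ for a unitary $U\in(A\cup B)''$.*

*Proof.* Let $C=C^*(A,B)$. By 2.3(a), $B$ is nuclear. In $\tilde C^{**}$ we have
$$d(\tilde A^{**},\tilde B^{**})\le d(\tilde A,\tilde B)\le4d(A,B)<1/600.$$
By 2.3(a) again, these biduals are conjugate by a unitary of $\tilde C^{**}$ at distance less than $1/50$ from $1$. Apply 3.3 to its component in $C^{**}$. ∎

## §4. Almost invariant projections

Let $M\subset L$ be von Neumann algebras with the same unit, and let $\epsilon>0$. We say that a projection $e\in L$ satisfies $(*)_\epsilon$ if

(a) $\|wew^*-e\|\le\epsilon$ for every unitary $w\in M$, and

(b) every contraction in $eLe$ is within $\epsilon$ of $eae$ for some contraction $a\in M$.

If $e$ satisfies $(*)_\epsilon$ and $p$ is a projection with $\|p-e\|\le t$, then $p$ satisfies $(*)_{\epsilon+4t}$.

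**4.1. Theorem.** *If $e$ satisfies $(*)_\epsilon$ with $\epsilon\le10^{-5}$, there is a projection $q\in M'\cap L$ with $\|q-e\|<10^3\epsilon$.*

For our application it is essential that $q$ lie in $L$. When $M$ is injective, (a) alone suffices, by averaging [4]. Condition (b) takes the place of injectivity.

We treat two special cases first. The finite case is Christensen's argument from [5].

**4.2. Lemma.** *If $M$ is finite and $e$ satisfies $(*)_\epsilon$ with $\epsilon\le10^{-4}$, there is a projection $q\in M'\cap L$ with $\|q-e\|\le2\epsilon$.*

*Proof.* Write a contraction $a\in M$ as $w|a|$ with $w$ unitary. By (a), $ewe$ is invertible in $eLe$, and $\|eae-(ewe)(e|a|e)\|\le\epsilon$. By (b), every contraction of $eLe$ therefore has distance at most $2\epsilon$ from the invertible elements. An isometry at distance less than $1$ from an invertible element is unitary. So $e$ is a finite projection.

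Hence the central support of $e$ in $L$ is a sum of central projections $z_j$ such that $Lz_j$ has a faithful normal semifinite trace which is finite on $ez_j$. Let $\mathcal K$ be the $\sigma$-weakly closed convex hull of the $wew^*$, for $w$ unitary in $M$. The $2$-norm is finite, lower semicontinuous and strictly convex on the compact convex set $\mathcal Kz_j$. It has a unique minimizer $k_j$, which must commute with $M$. Then $k=\sum k_j$ lies in $M'\cap L$ and $\|k-e\|\le\epsilon$. Apply 2.2(ii). ∎

In type III we use a normal structure argument in the manner of Brodskii and Milman. It may be compared with the theorem of Christensen and Evans [7] on derivations, which is a linear statement of the same kind. "Invariant" will mean invariant under conjugation by the unitaries of $M$.

**4.3. Lemma.** *Let $M$ be $\sigma$-finite and of type III, and suppose its center $Z$ is central in $L$. Let $e$ satisfy $(*)_\epsilon$ with $\epsilon\le10^{-4}$. Let $\mathcal P$ be a non-empty invariant set of projections in $L$, each within $1/100$ of $e$, of diameter at most $d$, where $0<d\le10^{-4}$.*

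*Then there is a non-empty invariant set $\mathcal P'$ of projections in $L$, of diameter at most $0.99d$, such that $\|p'-p\|\le d$ for all $p'\in\mathcal P'$ and $p\in\mathcal P$.*

*Proof.* Adjoin to $\mathcal P$ all sums $\sum z_jp_j$, where $p_j\in\mathcal P$ and the $z_j$ are projections in $Z$ with sum $1$. This preserves the hypotheses. Let $\mathcal K$ be the $\sigma$-weakly closed convex hull of $\mathcal P$. It has diameter at most $d$, and
$$0\le p(1-k)p\le d^2,\qquad0\le(1-p)k(1-p)\le d^2\qquad(p\in\mathcal P,\ k\in\mathcal K).\tag{1}$$
Indeed, these inequalities hold for $k\in\mathcal P$ and define a closed convex set.

Call a projection $z\in Z$ *good* if there are $p_1,p_2\in\mathcal P$ and a unitary $w\in M$ such that
$$e(x+wxw^*)e\,z\ge\tfrac12ez,\qquad\text{where }x=d^{-2}(p_1-p_2)^2 .\tag{2}$$
An orthogonal sum of good projections is good. So there is a good $z$ such that $z_0=1-z$ dominates no non-zero good projection.

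We claim that $\mathcal Pz_0$ has diameter at most $0.9d$. If not, then after interchanging two projections if necessary, we have $p_1,p_2\in\mathcal P$ with $\|(1-p_2)p_1z_0\|>0.9d$. The corresponding $x$ is a positive contraction with $\|p_1xp_1z_0\|>0.81$. Hence $\|exez_0\|>0.79$.

By (b) there is a self-adjoint contraction $a_0\in M$ with $\|(exe)^{1/2}-ea_0e\|\le\epsilon$. Since $a_0$ is the mean of two unitaries, (a) gives $\|(1-e)a_0e\|\le\epsilon$. So $a=a_0^2$ satisfies $\|e(x-a)e\|\le3\epsilon$. By (a) again,
$$\|ew(x-a)w^*e\|\le5\epsilon\quad\text{for every unitary }w\in M .$$
Also $\|az_0\|>3/4$. Thus the spectral projection $f$ of $az_0$ for $(3/4,1]$ has a non-zero central support $z_1\le z_0$ in $M$.

Choose a projection $g\le f$ with $g\sim f-g\sim f$. Both $g$ and $z_1-g$ have central support $z_1$. They are equivalent, since $M$ is $\sigma$-finite and of type III. Let $w\in M$ be a unitary interchanging them. Then $(a+waw^*)z_1\ge\frac34z_1$, and so
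$$e(x+wxw^*)e\,z_1\ge(\tfrac34-8\epsilon)ez_1 .$$
Thus $z_1$ is good. This contradiction proves the claim.

Now take $p_1,p_2,w$ satisfying (2) for $z$. Put $p_3=wp_1w^*$, $p_4=wp_2w^*$ and $m=\frac14\sum p_i$. Let $p\in\mathcal P$. The parallelogram identity gives
$$\big(p-\tfrac12(p_1+p_2)\big)^2=\tfrac12(p-p_1)^2+\tfrac12(p-p_2)^2-\tfrac14(p_1-p_2)^2\le d^2\big(1-\tfrac14x\big),$$
and similarly for $p_3,p_4$. By operator convexity of the square,
$$(p-m)^2\le d^2\big(1-\tfrac18(x+wxw^*)\big).$$
So (2) gives $\|(p-m)ez\|\le(15/16)^{1/2}d$. Since $\|p-e\|\le1/100$, we get $\|(p-m)pz\|\le0.979d$. By the claim the same bound holds on $z_0$. This bounds the off-diagonal corners of $p-m$ relative to $p$, and (1) bounds the diagonal corners. Hence $\|p-m\|\le0.98d$.

Therefore the invariant set
$$\mathcal K'=\{k\in\mathcal K:\|k-p\|\le0.98d\text{ for all }p\in\mathcal P\}$$
is non-empty. Each of its elements is within $0.98d$ of every element of $\mathcal K$, so its diameter is at most $0.98d$.

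Let $k\in\mathcal K$, $p\in\mathcal P$ and $y=k-p$. Then
$$k^2-k=pyp-(1-p)y(1-p)+y^2,$$
and (1) gives $\|k^2-k\|\le2d^2$. So $k$ is within $4d^2$ of its spectral projection for $(1/2,1]$. Let $\mathcal P'$ be the set of these spectral projections for $k\in\mathcal K'$. Since $0.98d+8d^2\le0.99d$, it has the required properties. ∎

**4.4. Corollary.** *For $M,L,e,\epsilon$ as in 4.3, there is a projection $q\in M'\cap L$ with $\|q-e\|\le100\epsilon$.*

*Proof.* Let $\mathcal P_0$ be the orbit of $e$, and apply 4.3 repeatedly. We obtain invariant sets $\mathcal P_n$ of diameter at most $d_n=(0.99)^n\epsilon$. All their elements are within $\sum d_n=100\epsilon\le1/100$ of $e$, so the process continues indefinitely. Any sequence $p_n\in\mathcal P_n$ is norm Cauchy, and its limit commutes with $M$. ∎

*Proof of 4.1.* By the comparison theory of projections,
$$M=\bigoplus_iM_i\mathbin{\bar\otimes}B(H_i),$$
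where each $M_i$ is $\sigma$-finite and is either finite or of type III. Let $Z_i$ be the center of $M_i$, and put $R=\bigoplus_iZ_i\mathbin{\bar\otimes}B(H_i)$. This algebra is generated by a directed family of finite dimensional subalgebras. Average $e$ over their unitary groups, take a $\sigma$-weak cluster point, and apply 2.2(ii). We obtain a projection $e'\in R'\cap L$ with $\|e'-e\|\le2\epsilon$. It satisfies $(*)_{9\epsilon}$.

Let $(f^i_{jk})$ be matrix units for $B(H_i)$, and let $r_i=f^i_{11}$. Identify $M_i$ with $r_iMr_i$, and put $L_i=Z_i'\cap r_iLr_i$. Then $e'r_i$ satisfies $(*)_{9\epsilon}$ for $M_i\subset L_i$. By 4.2 or 4.4 there is a projection $q_i\in M_i'\cap L_i$ within $900\epsilon$ of $e'r_i$. The projection
$$q=\sum_{i,j}f^i_{j1}q_if^i_{1j}$$
commutes with $M$, and $\|q-e'\|\le900\epsilon$. ∎

## §5. Completely positive almost isometries and conditional expectations

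Estimates like the following go back to [4]. We include a proof.

**5.1. Lemma.** *Let $\psi\colon M\to N$ be a linear bijection of von Neumann algebras with $(1-\delta)\|x\|\le\|\psi(x)\|\le\|x\|$, where $0<\delta<1$. If $w\in M$ is unitary and $y=\psi(w)$, then $yy^*\ge1-18\delta$.*

*Proof.* Let $0<\eta\le1$, and let $f,g$ be the spectral projections of $yy^*$ and $y^*y$ for $[0,1-\eta]$. Then $fy=yg$. Suppose that $f\ne0$. For $|\lambda|=\eta/4$ and a unit vector $\zeta$,
$$\|(y+\lambda f)\zeta\|^2\le1-\eta\|g\zeta\|^2+2|\lambda|\,\|g\zeta\|+|\lambda|^2\le1+2|\lambda|^2/\eta .$$
So $\|y+\lambda f\|\le1+\eta/16$.

On the other hand $x=\psi^{-1}(f)$ has norm at least $1$, so $w^*x$ has numerical radius at least $1/2$. For a suitable $\lambda$ of modulus $\eta/4$ we therefore have $\|w+\lambda x\|\ge1+\eta/8$. Hence $(1-\delta)(1+\eta/8)\le1+\eta/16$, which forces $\eta\le18\delta$. ∎

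**5.2. Theorem.** *Let $A$ be a separable C\*-algebra and $0<\delta\le10^{-12}$. Let $\varphi$ be a completely positive bijection of $A$ onto a C\*-algebra $B$ such that*
$$(1-\delta)\|a\|\le\|\varphi(a)\|\le\|a\|\qquad(a\in A).$$
*Then there is an isomorphism $\theta$ of $A$ onto $B$. Given a finite set $F\subset A$ and a representation $\sigma$ of $B$ on a separable Hilbert space $H$, we can choose $\theta$ so that*

(i) *$\|\theta(a)-\varphi(a)\|\le10^5\sqrt\delta\,\|a\|$ for $a\in F$;*

(ii) *$\sigma\circ\theta$ is unitarily equivalent to a representation $\rho$ of $A$ on $H$ with $\|\rho-\sigma\circ\varphi\|_{cb}\le3\cdot10^4\sqrt\delta$.*

*Proof.* We first adjoin units. The bijection $\varphi^{**}$ satisfies the same inequalities as $\varphi$. So $1=\varphi^{**}(h)$ for a self-adjoint $h\le(1-\delta)^{-1}$, whence $\varphi^{**}(1)\ge1-\delta$. Let $\psi\colon\tilde A\to\tilde B$ be the unital extension of $\varphi$. It is a completely positive bijection, and
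$$\psi^{**}(x,\lambda)=\big(\varphi^{**}(x)+\lambda(1-\varphi^{**}(1)),\ \lambda\big).$$
It follows that $\psi^{**}$ is bounded below by $1-2\delta$.

Paschke's construction [16] gives a separable Hilbert $\tilde B$-module $X$, a vector $\xi\in X$, and a unital representation of $\tilde A$ by adjointable operators, such that $\langle\xi,a\xi\rangle=\psi(a)$. The representation is faithful because $\psi$ is injective. Let $C$ be the algebra of all adjointable operators on $X$, and let $e\in C$ be the projection onto $\xi\tilde B$. We can then write
$$\tilde A\subset C,\qquad eCe=\tilde B,\qquad eae=\psi(a).$$

Put $M=\tilde A^{**}$ and $L=C^{**}$. Then $eLe=\tilde B^{**}$ and $exe=\psi^{**}(x)$ for $x\in M$. For a unitary $w\in M$, Lemma 5.1 gives
$$\|ew(1-e)\|^2=\|e-\psi^{**}(w)\psi^{**}(w)^*\|\le36\delta,$$
and the same holds for $w^*$. Thus $\|wew^*-e\|\le6\sqrt\delta$. Also every contraction in $eLe$ is within $2\delta$ of the compression of a contraction in $M$. So $e$ satisfies $(*)_{6\sqrt\delta}$.

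By 4.1 and 2.2(iii), there are a projection $q\in M'\cap L$ and a unitary $u\in L$ with
$$uqu^*=e,\qquad\|u-1\|<\gamma:=12000\sqrt\delta\le1/50 .$$
Let $D=eCe+(1-e)C(1-e)$. This is the range of a conditional expectation on $C$. Since $u\tilde Au^*$ commutes with $e$, it lies in $D^{**}$. The projection $e$ is central in $D$, and $eD=\tilde B$ is separable. Each contraction of $eD$ is within $2\delta$ of $eae$ for a contraction $a\in\tilde A$.

We may therefore apply all of 3.2 to $\tilde A,D\subset C$. For $\pi$ we take the representation of $C$ on $X\otimes_\sigma H$, where $\sigma$ is extended unitally. We obtain a surjective homomorphism
$$\theta\colon\tilde A\to\tilde B,\qquad\theta(a)=\lim_n\,(ew_n)(ev_nav_n^*e)(ew_n)^* .$$
Here $ew_n$ is a unitary of $\tilde B$, and $\|ev_nav_n^*e-\psi(a)\|\le6\gamma\|a\|$. Hence $\|\theta(a)\|\ge(1-2\delta-6\gamma)\|a\|$, and $\theta$ is injective.

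Let $\chi$ be the character of $\tilde B$ with kernel $B$. The same estimate shows that $\chi\circ\theta|_A$ has norm at most $6\gamma<1$. Being a homomorphism, it vanishes. Thus $\theta(A)\subset B$, and equality holds because both have codimension one in $\tilde B$.

Statement (i) follows from 3.2(i). For (ii), the map $\alpha(a)=euau^*$ is a homomorphism of $A$ into $\tilde B^{**}$ with $\|\alpha-\varphi\|_{cb}\le2\gamma$. The range of $\pi(e)$ is a copy of $H$, on which $eCe$ acts by $\sigma$. The unitary $z$ of 3.2(ii) commutes with $\pi(e)$, and its restriction to this range conjugates $\rho=\sigma\circ\alpha$ to $\sigma\circ\theta$. ∎

**5.3. Theorem.** *Let $A,B\subset B(H)$ be C\*-algebras, one of which is separable. Suppose there is a conditional expectation of $C^*(A,B)$ onto $B$.*

(i) *If $d(A,B)<10^{-13}$, then $A\cong B$.*

(ii) *If $H$ is separable and $d_{cb}(A,B)<10^{-13}$, then $UAU^*=B$ for a unitary $U$ on $H$.*

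(iii) *By 2.3(c), there is a universal $\gamma_0>0$ such that the conclusion of (ii) holds whenever $H$ is separable and $d(A,B)<\gamma_0$.*

*Proof.* Let $E$ be the expectation and put $\varphi=E|_A$. Fix $t$ with $d(A,B)<t\le10^{-13}$. If $a\in A$ and $b\in B$ are contractions with $\|a-b\|<t$, then $\|\varphi(a)-b\|<t$. Hence $\|\varphi(a)-a\|\le2t\|a\|$ for all $a\in A$, and $\varphi$ is bounded below by $1-2t$. Its range is closed and comes within $t$ of every contraction of $B$, so it is all of $B$. In particular both algebras are separable. Now (i) follows from 5.2 with $\delta=2t$.

If $H$ is separable, take for $\sigma$ the identity representation of $B$. Then 5.2(ii) gives a representation $\rho$ of $A$ on $H$ such that $\rho(A)$ is unitarily conjugate to $B$ and
$$\|\rho-\mathrm{id}_A\|\le\beta:=2t+3\cdot10^4\sqrt{2t}.$$
If $d_{cb}(A,B)<t$, the same bound holds in the completely bounded norm. It remains to show that $\rho$ is unitarily equivalent to $\mathrm{id}_A$.

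On $H\oplus H$ consider
$$\mathcal A=\{a\oplus\rho(a):a\in A\}+\mathbb C1,\qquad T=\begin{pmatrix}0&1\\0&0\end{pmatrix}.$$
Then $\|\operatorname{ad}T|_{\mathcal A}\|\le2\beta$. In case (ii), with $t=10^{-13}$, this holds in the completely bounded norm, and 2.3(b) gives $\operatorname{dist}(T,\mathcal A')<1$. In case (iii), 2.3(c) gives the same conclusion once $t=\gamma_0$ is so small that $2K\beta<1$.

Choose an element of $\mathcal A'$ at distance less than $1$ from $T$, and let $S$ be its upper right entry. Then $S$ is invertible and $aS=S\rho(a)$ for all $a\in A$. The unitary $\operatorname{pol}S$ gives the required equivalence. ∎

The next statement is the analogue of Takesaki's question with conditional expectations in place of open projections.

**5.4. Corollary.** *Let $E_1,E_2$ be conditional expectations on a C\*-algebra, with $\|E_1-E_2\|<10^{-13}$. If one of their ranges is separable, the ranges are isomorphic.*

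*Proof.* The distance between the ranges is at most $\|E_1-E_2\|$. ∎

**5.5. Examples.** Let $C$ be separable, and let $B\subset C$ be one of the following inclusions:

* $D\rtimes_r\Lambda\subset D\rtimes_r\Gamma$, for any subgroup $\Lambda$ of any countable group $\Gamma$;
* the fixed point algebra of an action of a compact group on $C$;
* a factor in a tensor product of unital C\*-algebras.

By 5.3, every C\*-subalgebra $A\subset C$ with $d(A,B)<10^{-13}$ is isomorphic to $B$. Nothing else is required of $A$.

## §6. Counter-examples, remarks and questions

**6.1. Separability is necessary.** For every $\epsilon>0$, [1, 6.2] gives non-isomorphic algebras and a complete order isomorphism $b\mapsto TbT^*$ between them, with $1-\epsilon\le T^*T\le1$. By [1, 7.1] these algebras can be realized as close hereditary subalgebras, one of which is a corner and hence the range of a conditional expectation. So 5.2, 5.3 and the isomorphism statement of 3.3 all fail without separability.

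**6.2. The isomorphism need not be uniformly close.** By [1, 6.4] and the remarks following it, $C([0,1])\otimes\mathcal K(\ell^2)$ has complete order automorphisms which are arbitrarily nearly isometric but stay away from all automorphisms. Thus the finite set in 5.2(i) cannot be replaced by the unit ball. Johnson's earlier example [11] shows the corresponding fact for (Q2).

**6.3. The expectation cannot simply be omitted.** The separable algebras constructed in [15] are arbitrarily close and are not unitarily conjugate. So 5.3(iii) is false without a hypothesis such as the conditional expectation.

**6.4. Remark.** Let $A,B$ be separable hereditary subalgebras of $C$ whose open projections are at distance less than $1/100$. Then 2.2(iii) provides the unitary required in 3.3. So for separable algebras and small distances, the theorems of [1, §3] and [8] are both instances of 3.3. Our method does not recover the constant $1$ or the $\sigma$-unital generality of [1].

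**6.5. Questions.** The following remain open here.

(i) If the map in 5.2 is only assumed positive, are $A$ and $B$ Jordan isomorphic? Our proof needs complete positivity to construct the module $X$.

(ii) Can relative weak injectivity be omitted from 3.3?
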